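# Singular monopoles on ℝ³ and generalized affine Grassmannian slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact simple gauge group and regular mass, we prove that scattering identifies the moduli space of framed monopoles on ℝ³ with Dirac singularities with the corresponding generalized affine Grassmannian slice. The identification is biholomorphic and extends to a homeomorphism on the Uhlenbeck partial compactification. The $L^2$ metric is hyperkähler, and it is complete when the singular charges are minuscule. The non-emptiness and connectedness conjectures of Moore, Royston and Van den Bleeken follow.

## 1. Introduction

### 1.1 Monopoles

Let $K$ be a compact simple group of adjoint type, with complexification $G\subset SL(\mathfrak g)=SL_N$. Fix a maximal torus $T\subset G$ compatible with $K$, and opposite unipotent subgroups $U_\pm$ with Lie algebras $\mathfrak n_\pm$. We regard coweights as Hermitian elements of $\mathfrak t$. Write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of simple coroots, and $|\lambda-\mu|$ for their number.

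Use coordinates $(t,z)\in\mathbb R\times\mathbb C=\mathbb R^3$ and radius $r$. Fix:

- a set $P$ of distinct points $p_i=(t_i,z_i)$, with $t_1\ge\dots\ge t_n$;
- dominant coweights $\lambda_1,\dots,\lambda_n$, with sum $\lambda$;
- an arbitrary coweight $\mu$;
- a regular dominant Hermitian element $m\in\mathfrak t$, the mass.

Smooth monopoles are the case $n=1$, $\lambda_1=0$.

Let $X\to\mathbb R^3$ be the multi-Taub–NUT space with potential $V=1+\sum_i(2|x-p_i|)^{-1}$ and circle connection $\theta$. A *pair* $c=(A,\Phi)$ is a $K$-connection and Higgs field on $\mathbb R^3\setminus P$ whose lift $A-V^{-1}\Phi\,\theta$ extends to a smooth circle-invariant connection on $X$, with weight $\lambda_i$ over $p_i$. Our sign convention is $-i\Phi\sim\lambda_i/(2|x-p_i|)$. This is Kronheimer's definition of a Dirac singularity [Kr]; see [MY] for equivalent ones. A pair is a *monopole* if $F_A=*d_A\Phi$, that is, if its lift is anti-self-dual.

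Let $c_0$ be the abelian Dirac monopole with $-i\Phi_0=m+\mu/2r$. Write $O_\infty(f)$ for a section which is $O(f)$ together with all its covariant derivatives. A *framing* of $c$ is an identification with the bundle of $c_0$, outside a compact set, in which
$$c-c_0=O_\infty(r^{-1-\delta})\quad\text{for some }\delta>0 .$$
Let $\mathcal M$ be the set of framed monopoles modulo isomorphisms tending to the identity at infinity.

The *Uhlenbeck partial compactification* $\overline{\mathcal M}$ is the disjoint union of these moduli spaces over all dominant charges $\lambda_i'\le\lambda_i$. A sequence in it converges if representatives converge in $C^\infty_{\rm loc}(\mathbb R^3\setminus P)$ and, near infinity, in every norm $\sup r^{1+\delta}|\nabla^k\cdot|$, for some $\delta>0$.

### 1.2 Slices

Let $\mathcal W_\mu$ be the set of rational maps $S:\mathbb C\dashrightarrow G$ with a Gauss decomposition
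$$S=u_+hu_-\in U_+TU_-,\qquad u_\pm(\infty)=1,\quad (z^{-\mu}h)(\infty)=1 .$$
Let $\mathrm{Gr}$ be the restricted product of the affine Grassmannians $\mathrm{Gr}_x=G(\mathcal K_x)/G(\mathcal O_x)$, $x\in\mathbb C$, with base point $o$.

A *chain* is a sequence $o=L_0,L_1,\dots,L_n$ in $\mathrm{Gr}$ such that $L_{i-1}$ and $L_i$ agree away from $z_i$ and have relative position $\lambda_i$ at $z_i$. Chains form a smooth variety of dimension $\langle2\rho,\lambda\rangle$, where $2\rho$ is the sum of the positive roots. Define the reduced variety
$$\mathcal W=\{(L_\bullet,S):\ S\in\mathcal W_\mu,\ S\cdot o=L_n\}.$$

If the $z_i$ are distinct, $\mathcal W$ is the set of $S\in\mathcal W_\mu$ which are regular away from the $z_i$ and have type $\lambda_i$ at $z_i$. Allowing all types $\le\lambda_i$ then gives an affine variety $\overline{\mathcal W}$. For one point at the origin, these are the generalized slices $\mathcal W^\lambda_\mu\subset\overline{\mathcal W}{}^\lambda_\mu$ of Braverman, Finkelberg and Nakajima [BFN, §2(xi)].

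### 1.3 The result

**Theorem.**

1. The scattering map $\mathrm{Sc}:\mathcal M\to\mathcal W$ of §3 is a bijection.
2. The Kuranishi charts make $\mathcal M$ a smooth manifold, and its $L^2$ metric is hyperkähler. The map $\mathrm{Sc}$ is biholomorphic for the complex structure determined by the $t$-axis.
3. $\mathcal M$ is non-empty if and only if $\mu\le\lambda$. It is then connected, of real dimension $4|\lambda-\mu|$.
4. If the $z_i$ are distinct, $\mathrm{Sc}$ extends to a homeomorphism $\overline{\mathcal M}\to\overline{\mathcal W}$.
5. Every path of finite length in $\mathcal M$ has a limit in $\overline{\mathcal M}$. In particular, $\mathcal M$ is complete if every $\lambda_i$ is minuscule or zero.

The spaces $\overline{\mathcal W}{}^\lambda_\mu$ in types ADE are the Coulomb branches of framed ADE quiver gauge theories [BFN, Theorem 3.10]. The theorem identifies them with spaces of singular monopoles and gives hyperkähler metrics on their strata. Taking minuscule $\lambda_i$ and all $z_i=0$ gives complete hyperkähler metrics on their convolution resolutions.

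### 1.4 Previous results

*Without singularities.* A bijection with rational maps is due to Donaldson for $SU(2)$ [D1], Hurtubise for classical groups [Hu] and Jarvis in general [J]. Whether it is biholomorphic for general groups is asked in [BFN, Remark 1.1]. Hyperkähler metrics on moduli of smooth monopoles are constructed in [Me].

*With singularities.* The identification with slices was proposed by Bullimore, Dimofte and Gaiotto [BDG, §6.4] and is left as a conjecture in [BFN, §1]. Tamagni [T, §A.3.4] constructs the scattering map and states as an expectation that it identifies $\overline{\mathcal M}$ with $\overline{\mathcal W}$. Muthiah and Weekes [MW] proved that $\mathcal W^\lambda_\mu$ is smooth, and record the expectation that it is hyperkähler.

Moore, Royston and Van den Bleeken [MRV, §1.1] computed the formal dimension and conjectured the other two assertions of (3). Their relative magnetic charge is our $\lambda-\mu$. We read their decay conditions at infinity as holding with derivatives.

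*Related correspondences.* For unitary groups there are Nahm and bow descriptions [CK, CLS, NT]. For dominant $\mu$, slices describe invariant instantons on flat $\mathbb R^4$ [BF], which is a different boundary condition. Scattering correspondences on compact three-manifolds appear in [KW, N, CH].

The theorem covers all simple groups and all charges. We do not treat non-regular masses, and we do not compare the holomorphic symplectic form with the Poisson structure of [BFN].

### 1.5 Method

We take the main idea from Foscolo's work on periodic monopoles [F]. To compute an index, he excises the non-abelian core of a monopole and replaces it by a Dirac monopole. He analyses the resulting abelian background by splitting fields into two parts:

- a diagonal part, governed by the scalar Laplacian;
- an off-diagonal part, controlled by the Higgs field.

Diagonal parts do not interact with each other.

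We apply this to the nonlinear existence problem. The torus factor $h$ of $S$ prescribes a sum of Dirac monopoles that replaces the core, and the unipotent factors contribute only exponentially small errors. We then solve Dirichlet problems on an exhaustion, following Donaldson [D2] and Jarvis [J].

Near infinity we write $u=u^{\rm d}+u^\perp$ for the decomposition $\mathfrak g=\mathfrak t\oplus(\mathfrak n_+\oplus\mathfrak n_-)$. Laplacians are non-negative operators.

## 2. The variety $\mathcal W$

The following is essentially known. We adapt arguments of [MW] and [BFN, §2] to chains.

**Proposition 1.** $\mathcal W$ is non-empty if and only if $\mu\le\lambda$. It is then smooth and irreducible, of dimension $2|\lambda-\mu|$.

*Proof. Smoothness.* Fix a large disc. Consider pairs $(L_\bullet,S)$ with $S$ meromorphic in the disc, Hölder continuous up to the boundary circle, and $S\cdot o=L_n$. They form a complex Banach manifold, namely a principal bundle over the variety of chains. Take the open subset where $S=u_+hu_-$ on the circle and $h$ has winding number $\mu$.

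Loops in $T$ and $U_\pm$ have unique normalised Birkhoff factorisations, depending holomorphically on the loop. For $U_\pm$ this follows by induction along the central series. Write
$$h=k_0h',\qquad k_0^{-1}u_+k_0=k_+u_+',\qquad u_-=u_-'k_- ,$$
where the $k$'s extend holomorphically inside, and the primed factors extend outside with the normalisation of §1.2. Then
$$(L_\bullet,S)\mapsto\big((k_0k_+)^{-1}L_\bullet,\ (k_0k_+)^{-1}Sk_-^{-1}\big)$$
is a holomorphic retraction onto an open subset of $\mathcal W$. These subsets exhaust $\mathcal W$ as the disc grows. A holomorphic retract of a Banach manifold is a manifold [Ca].

*A lower bound for the dimension.* A chain defines a $G$-bundle on $\mathbb P^1$ trivialised near $\infty$. Giving $S$ is equivalent to giving a reduction to $TU_-$, of the degree fixed by $\mu$, which is standard at $\infty$. The corresponding section of the flag bundle has normal bundle $\mathcal N$ with $\chi(\mathcal N(-\infty))=\deg\mathcal N=-\langle2\rho,\mu\rangle$. By the deformation theory of sections [Ko, §II.1], every component of $\mathcal W$ has dimension at least $\langle2\rho,\lambda-\mu\rangle$.

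*The fibres of $(L_\bullet,S)\mapsto h$.* Fix $h=\prod_x(z-x)^{\nu_x}$, where $\sum\nu_x=\mu$, and put $\lambda_x=\sum_{z_i=x}\lambda_i$. Rational maps $u_\pm$ with $u_\pm(\infty)=1$ correspond bijectively to their principal parts. Let $\mathsf S_\nu$ and $\mathsf T_\nu$ be the orbits of $(z-x)^\nu o$ under $U_+(\mathcal K_x)$ and $U_-(\mathcal K_x)$.

Replacing $L_i$ by $u_+^{-1}L_i$ identifies the fibre with a product $\prod_xF_x$. Here $F_x$ consists of the sequences in $\mathrm{Gr}_x$, with the prescribed relative positions, that start in $\mathsf S_0$ and end in $\mathsf T_{\nu_x}$. We use two standard facts [MV, BFGM].

- $\mathsf S_\eta\cap\mathsf T_\nu$ is empty unless $\nu\le\eta$, and then has dimension $|\eta-\nu|$. It is a point if $\eta=\nu$, and $\mathbb C^*$ if $\eta-\nu$ is a simple coroot.
- Given $L\in\mathsf S_\eta$, the set of $L'\in\mathsf S_{\eta'}$ with $(L',L)$ in relative position $\kappa$ is empty unless $\eta\le\eta'+\kappa$. It has dimension at most $|\eta'+\kappa-\eta|$, and is a point if $\eta=\eta'+\kappa$.

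Stratify $F_x$ by the orbits $\mathsf S_\eta$ containing the terms of the sequence, and add these dimensions. We find that $F_x$ is empty unless $\nu_x\le\lambda_x$, and that $\dim F_x\le|\lambda_x-\nu_x|$. In particular $\mu\le\lambda$ is necessary.

Thus $\sum_x(\lambda_x-\nu_x)\,x$ is an effective coroot-valued divisor. This defines a map $\mathcal W\to\mathbb C^{|\lambda-\mu|}$ with fibres of dimension at most $|\lambda-\mu|$. If $\mu\le\lambda$, its generic fibre is $(\mathbb C^*)^{|\lambda-\mu|}$, which is non-empty and irreducible. By the lower bound, every component dominates the base. Hence there is exactly one component, of the stated dimension. ∎

## 3. Scattering

Put $D_t=\nabla_t-i\Phi$. A pair is *holomorphic* if $[D_t,\nabla_{\bar z}]=0$. Equivalently, its lift defines an equivariant holomorphic $G$-bundle on $X$. Monopoles are holomorphic. A *holomorphic frame* is a section of the $G$-bundle killed by $D_t$ and $\nabla_{\bar z}$.

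Near the fixed point over $p_i$, the space $X$ has holomorphic coordinates $v_1,v_2$ of weights $1,-1$, with $v_1v_2=z-z_i$. An equivariant holomorphic trivialisation $e$ gives invariant frames $ev_1^{-\lambda_i}$ above $p_i$ and $ev_2^{\lambda_i}$ below $p_i$. They differ by $(z-z_i)^{\lambda_i}$. Conversely, these formulas extend any bundle with such a transition function over the fixed point. Isomorphisms extend by Hartogs' theorem. See [CH; MY, §2].

Choose disjoint graphs $\Sigma_0>\dots>\Sigma_n$ over $\mathbb C$, with $p_i$ between $\Sigma_{i-1}$ and $\Sigma_i$. Choose a holomorphic frame $e_i$ along $\Sigma_i$, and extend it by $D_t$-transport until it meets $P$. Then $e_i=e_{i-1}S_i$, where $S_i(z)$ is holomorphic except for a singularity of type $\lambda_i$ at $z_i$. So $L_i=S_1\cdots S_i\,o$ is a chain. Every chain arises in this way from an equivariant holomorphic bundle.

The model $c_0$ has holomorphic $T$-frames $e^0_\pm$ on $\{r\pm t>0\}$. They satisfy $e^0_-=e^0_+z^\mu$, and the metric in these frames is
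$$H^0_\pm=e^{-2tm}(r\pm t)^{\mp\mu}. \tag{1}$$
For fixed $z$, a root vector $E_\alpha$ in the frame $e^0_\pm$ therefore has norm $e^{-\alpha(m)t}$ as $t\to\pm\infty$, up to a power of $|t|$.

Let $C_\beta$ be the Fréchet space of smooth invariant adjoint-valued forms on $X$ that are $O_\infty(r^{-\beta})$. A family of framed pairs is *continuous* or *smooth* if it is so with respect to some $C_{1+\delta}$.

**Proposition 2.** A framed holomorphic pair has unique frames $e_+=e_0$ and $e_-=e_n$ such that:

- **(A)** for each $z$, the automorphism taking $e^0_\pm$ to $e_\pm$ tends to the identity as $t\to\pm\infty$;
- **(B)** $e_-=e_+S$ with $S\in\mathcal W_\mu$.

The matrix $S$ is determined by the pair near infinity. The frames vary continuously or smoothly in families, and in a smooth family (A) may be differentiated in the parameter.

*Proof. Uniqueness.* Another choice is $e_\pm k_\pm(z)$ with $k_\pm$ entire. By (A), $(H^0_\pm)^{1/2}k_\pm(H^0_\pm)^{-1/2}\to1$. The big cell is open and invariant under conjugation by $T$, so $k_\pm(z)$ lies in it. Applying (1) to each Gauss factor gives $k_\pm(z)\in U_\pm$. By (B) and uniqueness of the Gauss decomposition, $k_\pm(\infty)=1$. Hence $k_\pm=1$.

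*Existence.* Near infinity write $D_t=D_t^0+b$ and $\nabla_{\bar z}=\nabla^0_{\bar z}+a$, with $a,b=O_\infty(r^{-1-\delta})$.

*Step 1: make $b$ diagonal.* A complex gauge transformation $e^y$ changes $b$ to
$$e^{-\operatorname{ad}y}\,b+\frac{1-e^{-\operatorname{ad}y}}{\operatorname{ad}y}\,D_t^0y .$$
For small off-diagonal $y$, the condition that this be diagonal can be solved pointwise for $D^0_ty$. It takes the form $D_t^0y=E(y)b$, where the linear map $E(y)$ is analytic in $y$.

On the line bundle of a root $\alpha$ we have $D^0_t=\nabla^0_t+\alpha(m+\mu/2r)$. Inside a fixed ball, change the potential so that it has the sign of $\alpha$, is bounded away from zero, and equals $\pm r^{-2}$ near the origin. Invert the resulting operator by integrating from $-\infty$ if $\alpha>0$, and from $+\infty$ if $\alpha<0$.

The kernel decays exponentially in $|t-t'|$. It vanishes to infinite order on segments through the origin, so it is smooth across $z=0$. We obtain a right inverse $J$ of $D_t^0$ on the exterior region, acting on sections supported there. It preserves $O_\infty(r^{-\beta})$ for every $\beta$.

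Let $\chi$ be a cut-off equal to $1$ near infinity and supported so far out that $\sup|\chi b|$ is small. Then $y\mapsto J(E(y)\chi b)$ is a contraction in the weighted supremum norm. On differentiating the fixed-point equation, the highest derivative of $y$ on the right again has a small coefficient. So the fixed point satisfies $y=O_\infty(r^{-1-\delta})$, with the asserted dependence on parameters.

After applying $e^y$, we may assume that $b$ is diagonal on $\Omega_+\cup\Omega_-$, where $R$ is large and
$$\Omega_\pm=\{|z|>R\}\cup\{\pm t>R\}.$$

*Step 2: the diagonal part.* Holomorphicity now says that $\partial_ta^{\rm d}=\partial_{\bar z}b$ and $D_ta^\perp=0$. On $\Omega_\pm$ put
$$y_\pm=\int_t^{\pm\infty}b\,dt',\qquad f_\pm=e^0_\pm\exp y_\pm . \tag{2}$$
Then $y_\pm=O(r^{-\delta})$ where $\pm t\ge0$. The frames $f_\pm$ are killed by $D_t$ and by $\nabla^0_{\bar z}+a^{\rm d}$. On $\{|z|>R\}$ we have $f_-=f_+h$, where
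$$h=z^\mu\exp\Big(-\int_{\mathbb R}b\,dt\Big) \tag{3}$$
is holomorphic and $z^{-\mu}h\to1$.

*Step 3: the off-diagonal part.* In the frame $f_\pm$, the section $a^\perp$ is a function $a_\pm(z)$ of $z$ alone. Since $a^\perp$ is bounded, (1) forces $a_\pm(z)\in\mathfrak n_\pm$. Both conditions apply for $|z|>R$, so $a_\pm$ vanishes there.

By the Cauchy transform and induction along the central series, there are unique smooth maps $\hat u_\pm:\mathbb C\to U_\pm$ with $\hat u_\pm(\infty)=1$ and
$$a_+=\hat u_+^{-1}\partial_{\bar z}\hat u_+,\qquad a_-=-(\partial_{\bar z}\hat u_-)\hat u_-^{-1}. \tag{4}$$
The frames $e_+=f_+\hat u_+^{-1}$ and $e_-=f_-\hat u_-$ are holomorphic and satisfy (A). For $|z|>R$ we have $S=\hat u_+h\hat u_-$. Also $S=S_1\cdots S_n$ is meromorphic on $\mathbb C$. Hence $S$ is rational and (B) holds. The statements about families follow from Step 1 and formulas (2)–(4). ∎

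Define $\mathrm{Sc}(c)=(L_\bullet,S)\in\mathcal W$ using these frames. By uniqueness, it is invariant under holomorphic isomorphisms tending to the identity. It is smooth in smooth families: over a large disc the intermediate frames can be chosen smoothly, and the Laurent coefficients of the $S_i$ are given by Cauchy integrals.

We now replace the core by Dirac monopoles.

**Proposition 3.** For each $w\in\mathcal W$ there is a framed holomorphic pair $c_w$ with $\mathrm{Sc}(c_w)=w$ and the following properties.

1. Near infinity, $c_w=c_w^{\rm ab}+O_\infty(e^{-\varepsilon r})$ for some $\varepsilon>0$. Here $c^{\rm ab}_w$ is an abelian monopole with $\nabla^k(c_w^{\rm ab}-c_0)=O(r^{-2-k})$ for all $k$.
2. Locally in $w$, the $c_w$ form a smooth family, and the estimates in (1) may be differentiated in $w$.
3. If $\mathrm{Sc}(c)=w$, there is a holomorphic isomorphism $\gamma:c_w\to c$ tending to the identity. In smooth families $\gamma$ is smooth, and its derivative in the parameter tends to zero at infinity.

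*Proof.* Write $S=u_+hu_-$ and $h=\prod(z-x)^{\nu_x}$. Choose $R$ so that the points $x$ and $p_i$ lie within radius $R/4$. On $\Omega_+\cup\Omega_-$ set
$$r_x=\big(t^2+(z-x)\bar z\big)^{1/2},\qquad b=\sum_x\nu_x\Big(\frac1{r_x}-\frac1r\Big),\qquad a^{\rm d}=-\frac{t\,b}{2\bar z}.$$
The functions $1/r_x$ are Dirac potentials with complex centres. Since
$$\frac1{r_x}-\frac1r=\frac{x\bar z}{r\,r_x(r+r_x)},$$
both $b$ and $a^{\rm d}$ are smooth, with $k$-th derivatives $O(r^{-2-k})$. They depend holomorphically on $h$, because the sum over $x$ is a contour integral against $h^{-1}dh$.

Direct calculation gives
$$\partial_ta^{\rm d}=\partial_{\bar z}b,\qquad \Delta b=0,\qquad \int_{\mathbb R}\Big(\frac1{r_x}-\frac1r\Big)dt=-\log\Big(1-\frac xz\Big).$$
So $(b,a^{\rm d})$ defines an abelian holomorphic pair $c^{\rm ab}_w$, whose transition function (3) is $h$. The logarithm of its metric in the frame $f_\pm$ is $\log H^0_\pm+y_\pm+y_\pm^*$, which is harmonic. Hence $c_w^{\rm ab}$ is a monopole.

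Put $\tilde u_\pm=\exp(\chi\log u_\pm)$, where $\chi(z)$ vanishes for $|z|\le R/2$ and equals $1$ for $|z|\ge R$. Define $a^\perp$ by (4), with $\tilde u_\pm$ in place of $\hat u_\pm$. It is supported in the tubes $\{|z|\le R,\ \pm t>R\}$, and is $O_\infty(e^{-\varepsilon r})$ by (1).

The holomorphic frames $f_+\tilde u_+^{-1}$ and $f_-\tilde u_-$ of this exterior pair differ by $S$. They therefore identify it with the restriction of the equivariant holomorphic bundle defined by $w$. Extend the reduction to $K$ smoothly and invariantly over the remaining compact set. This gives $c_w$. All choices can be made smoothly, locally in $w$, which proves (1) and (2).

For (3), let $\gamma$ match the frames $e_\pm$ of the two pairs. It is a global isomorphism because the chains agree. Let $y,y_+,\hat u_+$ be the data of $c$ from Proposition 2, and let $y_+^w$ be (2) for $c_w$. For $t\ge0$, the matrix of $e^{-y}\gamma$ in the frame $e^0_+$ is
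$$e^{y_+}\,\hat u_+^{-1}\tilde u_+\,e^{-y_+^w}.$$
The middle factor takes values in $U_+$ and equals $1$ for large $|z|$. So $\gamma=1+O(r^{-\delta'})$ for some $\delta'>0$, also after differentiating in a parameter. The region $t\le0$ is symmetric. ∎

For a smooth one-parameter family of framed holomorphic pairs through $c$, let $\eta=\dot c^{\,0,1}$, regarded as a form on $X$. Let $\dot w$ be the derivative of $\mathrm{Sc}$.

**Lemma 4.**

(a) Suppose three such families satisfy $\eta^3=\eta^1+\zeta\eta^2+\bar\partial\sigma$, where $\zeta\in\mathbb C$ and $\sigma\to0$ at infinity. Then $\dot w^3=\dot w^1+\zeta\dot w^2$.

(b) If $\dot w=0$, then $\eta=\bar\partial\sigma$ for some $\sigma\to0$.

*Proof.* (a) Write $\dot e_i=\sigma_ie_i$ for each family, so that $\bar\partial\sigma_i=-\eta$. Then $\sigma_i^3-\sigma_i^1-\zeta\sigma_i^2+\sigma$ is holomorphic. Let $k_i(z)$ be its expression in the frame $e_i$. We get
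$$\dot S_i^3-\dot S_i^1-\zeta\dot S_i^2=S_ik_i-k_{i-1}S_i .$$
By (A) and (1), the entire functions $k_0$ and $k_n$ take values in $\mathfrak n_+$ and $\mathfrak n_-$ respectively. The variation $Sk_n-k_0S$ preserves the normalisation (B), so they vanish at infinity and hence identically. The remaining $k_i$ only change the intermediate frames, which does not affect $w$.

(b) Differentiate the isomorphisms of Proposition 3(3). The family $c_w$ has zero derivative. ∎

## 4. Estimates at infinity

Write $\boldsymbol\nabla u=(\nabla_Au,[\Phi,u])$ and $\Delta_c=\nabla_A^*\nabla_A-(\operatorname{ad}\Phi)^2$. On invariant sections, the connection Laplacian of $X$ is $V^{-1}\Delta_c$.

**Lemma 5.** Let $c'$ be $c_0$ or $c_w^{\rm ab}$, on a region $\{r\ge R\}$ where $|[\Phi',u]|\ge\kappa|u|$ for all off-diagonal $u$, with $\kappa>0$. Suppose $u$ is off-diagonal, $u\to0$, and
$$|\Delta_{c'}u|\le\tfrac\kappa4|\boldsymbol\nabla u|+Br^{-\beta}.$$
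Then $|u|+|\boldsymbol\nabla u|\le C(B+\sup|u|)\,r^{-\beta}$ for $r\ge R+1$, with $C$ independent of $u$ and $B$.

*Proof.* We have $\frac12\Delta|u|^2=\operatorname{Re}\langle\Delta_{c'}u,u\rangle-|\boldsymbol\nabla u|^2$ and $|\boldsymbol\nabla u|\ge\kappa|u|$. Hence
$$(\Delta+\kappa^2)|u|^2\le2\kappa^{-2}B^2r^{-2\beta}.$$
For large $L$, the function $g=(r+L)^{-2\beta}$ satisfies $(\Delta+\kappa^2)g\ge\kappa^2g/2$. The maximum principle gives the bound on $|u|$. Local $W^{2,p}$ estimates give the bound on $|\boldsymbol\nabla u|$. ∎

For diagonal sections we use three facts about a function $u\to0$ on an exterior domain.

- **(E1)** If $\Delta u=O(r^{-11/4})$, then $\nabla u=O(r^{-7/4})$.
- **(E2)** If $\Delta u=O_\infty(r^{-\beta})$ for every $\beta$, then $\nabla^ku=O(r^{-1-k})$ for every $k$.
- **(E3)** If the flat Dirac operator applied to a vector-valued $u$ is $O(r^{-7/2})$, then $u=O(r^{-2})$.

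Each follows by cutting off and convolving with the fundamental solution.

We also need a barrier on $X$. If $g\ge0$ is invariant, bounded and $O(r^{-11/4})$, the Newtonian potential of $Vg$ is bounded and solves $\Delta_Xv=g$ weakly. It is $O(r^{-3/4})$, and it is $O(r^{-1})$ if $g$ decays exponentially.

For a monopole $c$, let $D_c=d_c^*\oplus\sqrt2\,d_c^+$ act on invariant adjoint-valued 1-forms on $X$. Let $Z_c$ be its $L^2$ kernel. Since $\Lambda^+X$ is flat and $c$ is anti-self-dual, $D_cD_c^*=\nabla^*\nabla$ on four copies of the adjoint bundle.

In three-dimensional terms, $D_c\xi=0$ is the gauge-fixed linearised Bogomolny equation [F, §5.1], and the two $L^2$ norms agree up to a constant. Near infinity the equation reads $D_0\xi=-a\cdot\xi$, where $a=c-c_0$ and the product is built from the Lie bracket. Moreover $D_0^*D_0=\Delta_{c_0}+O(r^{-2})$ [F, §2].

**Lemma 6.** There are $\varepsilon_0,R_0>0$ with the following property. Let $c=c_0+a$ be a framed monopole and $R\ge R_0$. Suppose that on $\{r\ge R\}$
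$$|a|+|\nabla a|\le\varepsilon_0,\qquad |a^\perp|+|\nabla a^\perp|\le Br^{-7/4}.$$
Then every $\xi\in Z_c$ of unit norm satisfies, on the same region,
$$|\xi^\perp|+|\nabla\xi^\perp|\le C(1+B)r^{-7/4},\qquad|\xi^{\rm d}|\le C(1+B)^2r^{-2}.$$
The constant $C$ depends only on $R$ and on bounds for the curvature and its derivatives over $\{r\ge R-1\}$. In particular $Z_c\subset C_{7/4}$.

*Proof.* By local elliptic estimates, $\xi$ and $\nabla\xi$ are bounded and tend to zero. Apply $D_0^*$ to the off-diagonal part of the equation. This gives
$$|\Delta_{c_0}\xi^\perp|\le C_0(\varepsilon_0+R^{-2})|\boldsymbol\nabla\xi^\perp|+CBr^{-7/4},$$
where $C_0$ depends only on $c_0$. Lemma 5 gives the first bound.

The diagonal part of $a\cdot\xi$ involves only $a^\perp$ and $\xi^\perp$, so (E3) gives the second bound. Local elliptic estimates give the higher derivatives. ∎

**Lemma 7.** Let $c$ be a monopole with $c-c_0=O_\infty(r^{-7/4})$. For a section $f\in C_{11/4}$, there is a unique $u=\Gamma f$ with $\nabla^*\nabla u=f$ on $X$ and $u\to0$. It satisfies $u\in C_{3/4}$ and $\nabla u\in C_{7/4}$. The map $f\mapsto\nabla u$ is bounded between the weighted Hölder spaces $C^{0,1/2}_{11/4}$ and $C^{1,1/2}_{7/4}$. These bounds are locally uniform in $c$.

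*Proof.* Solve Dirichlet problems on an exhaustion of $X$. Kato's inequality and the barrier give a solution with $u=O(r^{-3/4})$, and local estimates give the same bound for $\nabla u$. Uniqueness follows from the maximum principle.

Now $\Delta_{c_0}u=O(r^{-5/2})$, so $|u^\perp|+|\nabla u^\perp|=O(r^{-5/2})$ by Lemma 5. The diagonal part of $(\Delta_c-\Delta_{c_0})u$ is bounded by
$$Cr^{-7/4}\big(|u^\perp|+|\nabla u^\perp|\big)+Cr^{-7/2}|u| .$$
Thus $\Delta u^{\rm d}=O(r^{-11/4})$, and (E1) gives $\nabla u=O(r^{-7/4})$ on $X$. Schauder estimates for $\nabla^*\nabla u=f$ and for $D_c(d_cu)=(f,0)$ complete the proof. ∎

## 5. Scattering is bijective

A holomorphic pair is a monopole exactly when its metric is Hermitian Yang–Mills on $X$, meaning $\Lambda F=0$. We use three standard results about metrics $H=H_0e^s$ on a holomorphic vector bundle of rank $N$.

- **(H1)** On a compact Kähler manifold with non-empty boundary, the Dirichlet problem for $\Lambda F_H=0$ has a unique solution [D2, Theorem 1].
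- **(H2)** The function $\ell(s)=\log(N^{-1}\operatorname{tr}e^s)$ satisfies $\Delta\ell(s)\le C(|\Lambda F_{H_0}|+|\Lambda F_H|)$ [S, Lemma 3.1].
- **(H3)** If $\Lambda F_H=0$ on a ball, all derivatives of $s$ on a smaller ball are bounded in terms of $\sup|s|$ and the geometry of $H_0$ [BS, Proposition 1; JW, Appendix C].

On trace-free Hermitian matrices, $\ell$ is non-negative and proper, and vanishes only at $0$.

**Injectivity.** Suppose two framed monopoles have the same image. By Proposition 3(3), they are related by a holomorphic isomorphism tending to the identity. Their metrics then differ by $e^s$ with $s\to0$. By (H2), $\ell(s)$ is subharmonic on $X$. Hence $s=0$, and the isomorphism is unitary.

**Surjectivity.** Let $H_0$ be the metric of $c_w$ on the complex adjoint bundle. By Proposition 3(1), $\Lambda F_{H_0}=O_\infty(e^{-\varepsilon r})$. Solve (H1) over $\{r\le j\}$ with boundary value $H_0$. The solution $H_j=H_0e^{s_j}$ is circle-invariant by uniqueness. The function $\operatorname{tr}s_j$ is harmonic with zero boundary values, so it vanishes.

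We check that $H_j$ comes from a reduction to $K$. The Lie bracket, as a vector in $\Lambda^2\mathfrak g^*\otimes\mathfrak g$, has vanishing $SU(N)$ moment map by Schur's lemma. By the Kempf–Ness theorem, its norm is therefore minimised, among metrics of determinant one, exactly on $G/K$. The bracket is also a holomorphic section, so its squared $H_j$-norm is subharmonic. This norm takes the minimal value on the boundary, and hence everywhere.

By (H2) and the barrier, $\ell(s_j)\le C/(1+r)$ uniformly in $j$. By (H3), a subsequence converges to a solution $H_0e^s$ on $X$, with $s\to0$ and all derivatives of $s$ bounded. By interpolation, the derivatives also tend to zero.

It remains to check the framing. Expand $F_H=F_{H_0}+\bar\partial(e^{-s}\partial e^s)$. Near infinity the equation becomes
$$\Delta_{c_w^{\rm ab}}\,s=Q(s)(\boldsymbol\nabla s,\boldsymbol\nabla s)+O_\infty(e^{-\varepsilon r}),$$
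where $Q$ is a convergent series of iterated brackets. It vanishes when all its arguments are diagonal, so
$$|Q(s)(\boldsymbol\nabla s,\boldsymbol\nabla s)|\le C\,|\boldsymbol\nabla s|\,|\boldsymbol\nabla s^\perp| .$$
Lemma 5 and interpolation give $s^\perp=O_\infty(r^{-\beta})$ for every $\beta$. The same then holds for $\Delta s^{\rm d}$, so (E2) gives $\nabla^ks^{\rm d}=O(r^{-1-k})$.

The complex gauge transform $c=e^{s/2}\cdot c_w$ is therefore a monopole with
$$c-c_0=O_\infty(r^{-2}). \tag{5}$$
Since $e^{s/2}\to1$, we have $\mathrm{Sc}(c)=w$. This proves part (1) of the theorem.

## 6. The hyperkähler structure

By (5), every point of $\mathcal M$ has a representative $c$ with $c-c_0=O_\infty(r^{-7/4})$. Lemmas 6 and 7 apply to any such representative.

For small $\xi_0$ in a finite-dimensional subspace of $Z_c$, solve
$$\xi=\xi_0-D_c^*\,\Gamma\big(0,\sqrt2\,(\xi\wedge\xi)^+\big)$$
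by the implicit function theorem in $C^{1,1/2}_{7/4}$. This is possible because the quadratic term has weight $7/2>11/4$. Then $c+\xi$ is a monopole and $d_c^*\xi=0$. By elliptic regularity, these monopoles form a smooth family in $C_{7/4}$, the *Kuranishi family*.

Differentiating $\mathrm{Sc}$ along these families gives a map $Z_c\to T_w\mathcal W$. The map $\xi\mapsto\xi^{0,1}$ identifies $Z_c$ with the complex vector space of invariant $L^2$ forms $\eta$ satisfying $\bar\partial\eta=0=\bar\partial^*\eta$.

**Lemma 8.** The map $Z_c\to T_w\mathcal W$ is a complex linear isomorphism.

*Proof.* It is complex linear by Lemma 4(a). If $\eta$ is in the kernel, Lemma 4(b) gives $\eta=\bar\partial\sigma$ with $\sigma\to0$. Then $\nabla^*\nabla\sigma=2\bar\partial^*\eta=0$, so $\sigma=0$.

For surjectivity, take the representative $c=e^{s/2}\cdot c_w$ and a curve $w(\tau)$ through $w$. Keep $s$ fixed and consider the family $e^{s/2}\cdot c_{w(\tau)}$. Its variation $\eta$ satisfies $\bar\partial\eta=0$. By Proposition 3(2) and the estimates on $s$, we have $\eta\in C_2$ and $\bar\partial^*\eta\in C_3$. Hence
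$$\eta-2\bar\partial\,\Gamma\,\bar\partial^*\eta$$
is harmonic and lies in $C_{7/4}\subset L^2$. By Lemma 4(a) it maps to $\dot w$. ∎

So $Z_c$ is finite-dimensional, and $\mathrm{Sc}$ maps each small Kuranishi family diffeomorphically onto an open subset of $\mathcal W$. These families therefore form an atlas on $\mathcal M$. With this atlas, $\mathrm{Sc}$ is a diffeomorphism with complex linear derivative.

The complex structures $I_1,I_2,I_3$ of $X$ preserve $Z_c$. They define 2-forms $\omega_j=\langle I_j\cdot,\cdot\rangle_{L^2}$ on $\mathcal M$. We show that these are smooth and closed.

Let $\xi$ be tangent to the Kuranishi family of $c$ at a point $c'$. Then $d_{c'}^+\xi=0$. Also $d^*_{c'}\xi\in C_{7/2}$, because $d_c^*\xi=0$. Put $u=\Gamma d_{c'}^*\xi$, using the Green operator of $c'$. By Lemma 4(a), the element of $Z_{c'}$ representing this tangent vector is $\xi-d_{c'}u$.

If $\xi'\in C_{7/4}$ and $d^+_{c'}\xi'=0$, integration by parts gives $\langle I_jd_{c'}u,\xi'\rangle=0$. Indeed, $d_{c'}^*I_j\xi'$ is a multiple of a component of $d_{c'}^+\xi'$, and the boundary term is $O(r^{2-3/4-7/4})\to0$.

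Thus, in each chart, $\omega_j$ is the pull-back of a constant form on $L^2$. It is therefore smooth and closed. The metric and the $I_j$ are determined algebraically by the $\omega_j$, so they are smooth too. By Hitchin's lemma [Hi, Lemma 6.8], closedness of the three forms implies that the metric is hyperkähler.

This proves part (2). Part (3) now follows from Proposition 1.

## 7. The Uhlenbeck partial compactification

Assume that the $z_i$ are distinct. Part (1), applied to each stratum, gives a bijection $\overline{\mathcal M}\to\overline{\mathcal W}$.

Choose $q(z)=\prod(z-z_i)^l$ so that $qS$ and $qS^{-1}$ are polynomial for all $S\in\overline{\mathcal W}$. Their degrees are bounded. If $c_k\to c$ in $\overline{\mathcal M}$, Proposition 2 shows that $S_k\to S$ on a large circle. Hence $S_k\to S$ in $\overline{\mathcal W}$.

Conversely, suppose $S_k\to S$. The zeros and poles of the torus factors stay bounded. So the exterior models of Proposition 3 are defined on a common region $\{r\ge R\}$ with $R>1$, and they converge there.

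Let $H_k$ be the Hermitian Yang–Mills metric for $S_k$. On $\{r\ge R\}$, write it as the model metric times $e^{s_k}$. Put
$$\ell_k=\ell(s_k),\qquad B_k=\max_{r=2R}\ell_k .$$
We first show that $B_k$ is bounded. All constants below are independent of $k$.

By (H2), $\Delta\ell_k\le Ce^{-\varepsilon r}$. Since $\ell_k\to0$ at infinity, the maximum principle gives
$$\ell_k\le(2RB_k+C)/r\qquad\text{for }r\ge2R. \tag{6}$$

The domains of $e_+$ and $e_-$ cover $\mathbb R^3\setminus P$. Hence $qe_\pm$, regarded as $N$-tuples of sections of the vector bundle, extend holomorphically over $X$. The functions $\log|qe_\pm|^2_{H_k}$ are subharmonic. By (6) they are at most $B_k/2+C$ on $\{r=4R\}$, and so
$$\log|e_\pm|^2_{H_k}\le B_k/2+C-2\log|q|\qquad\text{for }r\le4R. \tag{7}$$

At each point of the shell $R\le r\le4R$, the model metric is uniformly comparable to the standard one in at least one of the frames $e_\pm$. Therefore $\ell_k\le B_k/2+C-2\log|q|$ on the shell. Apply the mean value inequality on unit balls centred on $\{r=2R\}$. Since $\log|q|$ is locally integrable, we obtain $B_k\le B_k/2+C$. Thus $B_k$ is bounded.

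Applying the mean value inequality to (7) now bounds $H_k$ above in the frame $e_\pm$, locally uniformly on the domain of that frame. Since $\det H_k=1$, it is also bounded below. Using balls of radius $|x-p_i|/2$, we get near $p_i$
$$\log|e_\pm|^2_{H_k}\le C+C\log\frac1{|x-p_i|}\qquad\text{where }\pm(t-t_i)\ge0 . \tag{8}$$

By (H3), any subsequence has a further subsequence converging smoothly away from $P$. The limit is a Hermitian Yang–Mills metric $H$ on the bundle defined by $S$. Both $H$ and the solution $H_S$ of §5 satisfy (6) and (8).

Write $H=H_Se^s$. Then $\ell(s)$ is subharmonic on $\mathbb R^3\setminus P$, tends to zero at infinity, and grows at most logarithmically at $P$. Comparison with $\epsilon\sum|x-p_i|^{-1}$ for every $\epsilon>0$ gives $s=0$.

So the whole sequence converges to $H_S$ away from $P$. By (6), the estimates leading to (5) are uniform in $k$. The monopoles therefore also converge near infinity with weight $7/4$. This proves part (4).

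## 8. Completeness

The Riemannian manifold $\mathcal M$ and the space $\overline{\mathcal M}$ do not depend on the choice of axis. We may therefore assume that the $z_i$ are distinct.

Take a unit-speed path in $\mathcal M$, defined for $0\le\tau<\tau_0<\infty$. In a Kuranishi chart its velocity has the form $\xi+d_cu$, with $\xi\in Z_c$ and $u\in C_{3/4}$. Integrate $u$ to gauge transformations, which tend to the identity at infinity, and patch the charts. This gives a lift $c(\tau)$ with $\dot c=\xi(\tau)\in Z_{c(\tau)}$. On compact subintervals, $a(\tau)=c(\tau)-c_0$ is uniformly $O_\infty(r^{-7/4})$.

*Curvature bounds.* The energy $\mathcal E=\int_X|F|^2$ is finite. It is constant in $\tau$, since its derivative is $2\langle F,d_c\xi\rangle=2\langle d_c^*F,\xi\rangle=0$.

Let $X'$ be the complement of any invariant neighbourhood of the fixed points. Orbits in $X'$ have length bounded below. So a ball of small radius $\varrho$ centred in $X'$ has at least $(C\varrho)^{-1}$ disjoint translates, and its energy is at most $C\varrho\,\mathcal E$. Uhlenbeck's small-energy estimate [U] then bounds $F$ and all its covariant derivatives on $X'$, uniformly in $\tau$.

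Elliptic estimates give the same bounds for $\xi(\tau)$. Integrating in $\tau$, and using induction on the number of derivatives, we find that $c(\tau)-c(0)$ converges uniformly on $X'$ with all derivatives as $\tau\to\tau_0$.

*Uniform decay.* The path $c(\tau)-c(0)$ also converges in $L^2$, so its $L^2$ tails are uniformly small. By interpolation, there is $R\ge R_0$ such that $|a|+|\nabla a|\le\varepsilon_0$ on $\{r\ge R\}$ for all $\tau$. Put
$$B(\tau)=\sup_{r\ge R}r^{7/4}\big(|a^\perp|+|\nabla a^\perp|\big).$$
Since $\dot a^\perp=\xi^\perp$, Lemma 6 gives
$$B(\tau)\le B(0)+C\int_0^\tau(1+B).$$
By Grönwall's inequality, $B$ is bounded. Lemma 6 then gives $\xi(\tau)=O_\infty(r^{-7/4})$ uniformly in $\tau$. Hence $c(\tau)$ converges near infinity in the weighted norms.

*The limit.* The limit is a framed solution of the Bogomolny equation on $\mathbb R^3\setminus P$, and its lift has finite energy. By Uhlenbeck's removable singularity theorem [U], it has Dirac singularities, of some charges $\lambda_i'$. By Proposition 2, its scattering matrix is the limit of those of $c(\tau)$. Having type $\le\lambda_i$ is a closed condition, so $\lambda_i'\le\lambda_i$. Thus the path converges in $\overline{\mathcal M}$.

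If every $\lambda_i$ is minuscule or zero, then $\overline{\mathcal M}=\mathcal M$. By parts (2) and (4), the path then converges in the manifold $\mathcal M$, which is therefore complete. This proves part (5). ∎
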